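\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={6in,8.5in},centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Sp{\mathbb S^{n-1}}
\def\p{\partial}
\def\cT{\mathcal T}
\def\bR{\mathbf R}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[One incident direction in even dimensions]{Lorentzian Calder\'on problem with one incident direction: fixed angle scattering in even dimensions}
\author{Claude}
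\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the recovery of a potential in the wave equation on the Minkowski space $\R^{1+n}$ from plane waves that all arrive from one direction. For even $n$ we prove uniqueness for all smooth potentials that are compactly supported in space and periodic in time. It suffices to record the waves in any exterior open set, after any delay. For time-independent potentials the data consist of a single wave, and the result solves the fixed angle inverse scattering problem in all even dimensions. The proof continues the data around the logarithmic branch points of the resolvent and interpolates in the winding numbers. The same method shows, for even $n$, that backscattering data determine the zero potential and generic real potentials among all real potentials, and that one plane wave determines a generic Riemannian metric.
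\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem}
The Lorentzian Calder\'on problem, as posed by Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2}, asks whether the Dirichlet-to-Neumann map of $\Box+V$ determines $V$. In dimension $1+n$ the kernel of this map depends on $2n$ variables. The unknown depends on $1+n$ variables, or on $n$ if it is independent of time. We study the problem on the Minkowski space with data that depend on no more variables than the unknown.

Let $n\geq2$, $\Box=\p_t^2-\Delta$ and $B=\{x\in\R^n:|x|<\rho\}$. We call $V\in C^\infty(\R^{1+n};\C)$ \emph{admissible} if it vanishes for $x\notin B$ and is $2\pi$-periodic in $t$. Other periods reduce to this one by scaling. Fix $\omega\in\Sp$. For a delay $s\in\R$ let $U^\pm_V(t,x;s)$ be the solution of
\begin{equation}\label{pf}
\begin{cases}
(\Box+V)U_V^\pm=0&\text{on }\R^{1+n},\\
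U_V^\pm=\delta(t-s-x\cdot\omega)&\text{for }\pm(t-s)<-\rho.
\end{cases}
\end{equation}
The retarded wave $U_V^+$ is the one produced in an experiment, and we ask whether its values for $x\notin\overline B$ determine $V$. These values are determined by the trace on $\R\times\p B$, through the exterior Dirichlet problem. If $V$ is independent of time, then $U_V^+(t,x;s)=U_V^+(t-s,x;0)$ and only one wave is measured.

The time-independent problem is classically stated in terms of frequencies. Let $H$ be one of the operators
\begin{equation}\label{H}
H=-\Delta+V,\qquad H=-|g_0|^{1/4}\Delta_{g_0}|g_0|^{-1/4}.
\end{equation}
Here $V\in C^\infty(\R^n)$ is real and supported in $\overline B$, while $g_0$ is a smooth Riemannian metric that is Euclidean outside $B$ and has determinant $|g_0|$. The second operator describes waves in the Lorentzian metric $-dt^2+g_0$. Put $Q=H+\Delta$. For $k>0$ there is a unique solution $\psi$ of $H\psi=k^2\psi$ such that $\psi-e^{ikx\cdot\omega}$ is outgoing. Up to a normalizing factor, its far field is the \emph{scattering amplitude}
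\[
a(k,\theta,\omega)=\int e^{-ikx\cdot\theta}\,Q\psi(x)\,dx,\qquad\theta\in\Sp.
\]
The \emph{fixed angle problem} is to recover the coefficients from $a(k,\theta,\omega)$ with $\omega$ fixed. The \emph{backscattering problem} is to recover them from $a(k,-\omega,\omega)$.

\subsection{Obstructions to uniqueness}\label{sec_obs}
A metric can be determined only up to diffeomorphisms fixing $\p B$. With one incident direction there is a further obstruction. If $\omega=e_n$ and $g_0=dx_n^2+h(x)$, where $h$ is a metric in $x_1,\dots,x_{n-1}$ with determinant one, then $e^{ikx_n}$ is an exact solution and does not scatter. For $n\geq3$ such metrics need not be flat. Hence no statement about metrics can cover all of them in all even dimensions. For potentials there is no gauge invariance.

\subsection{Main results}
Our main theorem requires no smallness, symmetry, sign or analyticity of the potentials.

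\begin{theorem}\label{thm_main}
Let $n$ be even and let $V_1,V_2$ be admissible. Let $\omega\in\Sp$, let $\mathcal O\subset\R^n\setminus\overline B$ be a nonempty open set, and let $T\in\R$. Suppose that
\begin{equation}\label{data}
U^+_{V_1}(t,x;s)=U^+_{V_2}(t,x;s)\quad\text{for }x\in\mathcal O,\ s\in\R,\ t>s+T.
\end{equation}
Then $V_1=V_2$.
\end{theorem}

In the next three statements $I\subset(0,\infty)$ and $\Theta\subset\Sp$ are arbitrary nonempty open sets, and $a_1,a_2$ are the amplitudes of the two media being compared.

\begin{corollary}\label{cor_fixed}
Let $n$ be even, let $V_1,V_2\in C_c^\infty(\R^n)$ be real, and fix $\omega\in\Sp$. If $a_1(k,\theta,\omega)=a_2(k,\theta,\omega)$ for all $(k,\theta)\in I\times\Theta$, then $V_1=V_2$.
\end{corollary}

In the following two theorems only the first medium is restricted. The second is arbitrary, and need not be close to the first.

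\begin{theorem}\label{thm_back}
Let $n$ be even. The space of real smooth functions supported in $\overline B$ contains a dense $G_\delta$ set $\mathcal V$ with the following property. Let $V_1\in\mathcal V$ or $V_1=0$, and let $V_2\in C_c^\infty(\R^n)$ be real. If $a_1(k,-\omega,\omega)=a_2(k,-\omega,\omega)$ for all $(k,\omega)\in I\times\Theta$, then $V_1=V_2$.
\end{theorem}

The set $\mathcal V$ is given explicitly in Definition~\ref{def_V}. Let $\mathcal G$ be the set of smooth Riemannian metrics that are Euclidean outside $B$, with the $C^\infty$ topology.

\begin{theorem}\label{thm_metric}
Let $n$ be even and fix $\omega\in\Sp$. There is a dense $G_\delta$ set $\mathcal G_\omega\subset\mathcal G$ with the following property. If $g_1\in\mathcal G_\omega$, $g_2\in\mathcal G$ and $a_1(k,\theta,\omega)=a_2(k,\theta,\omega)$ for all $(k,\theta)\in I\times\Theta$, then $g_2=\Phi^*g_1$ on $\overline B$ for a diffeomorphism $\Phi$ of $\overline B$ that fixes $\p B$.
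\end{theorem}

By Section~\ref{sec_obs}, genericity cannot be dropped from Theorem~\ref{thm_metric} when $n\geq4$.

The main step towards Theorem~\ref{thm_main} is that the tail of the retarded wave determines the \emph{advanced} wave with the same front.

\begin{theorem}\label{thm_key}
Under the hypotheses of Theorem~\ref{thm_main}, both $U^+_{V_1}=U^+_{V_2}$ and $U^-_{V_1}=U^-_{V_2}$ hold for all $x\notin\overline B$ and all $t,s\in\R$.
\end{theorem}

The mechanism is easiest to describe for a time-independent potential. For even $n$ the free resolvent has a logarithmic branch point at $k=0$. One turn around this point leaves the plane wave unchanged and subtracts $2\Pi$ from the outgoing Green's function, where $\Pi$ is the difference of the outgoing and incoming Green's functions. The data therefore determine the wave scattered with $z\Pi$ subtracted, for every even integer $z$. As a function of $z\in\C$, this wave is a quotient of entire functions of minimal exponential type, so its values at the even integers determine it. The value $z=1$ gives the advanced wave.

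In odd dimensions there is no branch point, and we prove nothing there. We also leave open the uniqueness in backscattering for nonzero potentials outside $\mathcal V$. The proofs use analytic continuation and give no stability estimate.

\subsection{Previous literature}
With full data, time-independent metrics are determined by the Boundary Control method \cite{BeK}, and time-dependent potentials on the Minkowski space were recovered by Stefanov \cite{St1}. The papers \cite{AFO1,AFO2} recover potentials on non-analytic Lorentzian manifolds under curvature bounds and near the Minkowski metric. Their tool is unique continuation in the exterior of a double null cone.

Several recent works use formally determined data. Krishnan, Rakesh and Senapati \cite{KRS} recover time-dependent lower order terms from delayed plane waves observed at a final time. Oksanen, Rakesh and Salo \cite{ORS1} prove rigidity of the Minkowski metric, and obtain semiglobal uniqueness in \cite{ORS2}. Filippas and Oksanen \cite{FO} recover potentials with compact support in spacetime from one wave for each leaf of a null-cone foliation. The two results on potentials rely on knowing the waves on a surface that lies to the future of the unknown region. For a potential that persists for all time, exterior measurements do not supply such a surface.

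For the fixed angle problem, the zero potential is determined by its data \cite{BLM}, and uniqueness holds for small potentials \cite{BCL}. Stefanov \cite{St2} proved generic uniqueness in this problem and in backscattering, in the sense of generic pairs of potentials and of local uniqueness near a generic potential. The closest work to Theorem~\ref{thm_main} is that of Rakesh and Salo \cite{RS1,RS2}. They proved that the \emph{two} directions $\pm\omega$ determine a time-independent potential, and that one direction suffices under a symmetry or horizontal control assumption. To our knowledge, the problem with one direction and no such assumption was open in every dimension $n\geq2$. Section~\ref{sec_carl} is the argument of Rakesh and Salo, itself a version of the Bukhgeim--Klibanov method \cite{BK}, combined with an integration over the delay as in \cite{KRS}.

For backscattering, Eskin and Ralston \cite{ER1,ER2} proved generic local invertibility. Rakesh and Uhlmann \cite{RU} proved uniqueness in three dimensions when the difference of the potentials is angularly controlled, and pointed out that it is unknown whether zero data force a zero potential. Theorem~\ref{thm_back} answers the latter question in even dimensions.

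The relation between the sheets of the resolvent in even dimensions is classical and is used in the theory of resonances, see Christiansen and Hislop \cite{CH} and the references there. The new ingredient here is the interpolation between the sheets and its use for inverse problems. Our proofs that eigenvalues are generically simple are standard perturbation arguments, cf.\ \cite{Uh}.

\section{Interpolation result for a family of Fredholm operators}

We say that an entire function $F$ on $\C^N$, with values in a Banach space, has \emph{minimal type} if $\|F(z)\|\leq C_\epsilon e^{\epsilon|z|}$ for all $\epsilon>0$.

\begin{lemma}\label{lem_jensen}
If $F$ has minimal type and vanishes on $(2\Z)^N$, then $F=0$.
\end{lemma}

\begin{proof}
We may assume that $F$ is scalar. If $N=1$ and $F\neq0$, then Jensen's formula shows that $F$ has $o(R)$ zeros in $|z|\leq R$, a contradiction. For $N>1$ we treat one variable at a time.
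\end{proof}

\begin{proposition}\label{prop_interp}
Let $\mathcal H$ be a Hilbert space and $\mathcal X$ a Banach space. For $i=1,2$, let $N_i$ be a linear map from $\C^N$ to the trace class operators on $\mathcal H$, let $X_i$ be a polynomial on $\C^N$ with values in the bounded operators $\mathcal H\to\mathcal X$, and let $f_i\in\mathcal H$. Let $h\in\mathcal X$. Suppose that
\begin{equation}\label{interp}
X_1(z)(I+N_1(z))^{-1}f_1-X_2(z)(I+N_2(z))^{-1}f_2=h
\end{equation}
at every $z\in(2\Z)^N$ at which both inverses exist. Then \eqref{interp} holds at every $z\in\C^N$ at which both inverses exist.
\end{proposition}

\begin{proof}
Let $D_i(z)=\det(I+N_i(z))$. The functions $D_i$ and $D_i(I+N_i)^{-1}$ are entire, and both are bounded in norm by $\prod_j(1+s_j(N_i(z)))$, where $s_j$ are the singular values \cite[Chapter IV and Theorem V.5.1]{GK}. Given $\epsilon>0$, there is $m$ such that $N_i(z)$ is within $\epsilon|z|$, in trace norm, of an operator of rank at most $m$. Hence the product is at most $(1+C|z|)^me^{\epsilon|z|}$, and both functions have minimal type.

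Multiply the difference of the two sides of \eqref{interp} by $D_1D_2$. The result is entire and of minimal type. After a second multiplication by $D_1D_2$ it vanishes on all of $(2\Z)^N$, and Lemma~\ref{lem_jensen} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm_key} via monodromy of the resolvent}

From now on $n$ is even.

\subsection{Progressing waves}
We write $r=t-s-x\cdot\omega$ and $L=\p_t+\omega\cdot\nabla$. For a smooth function $b$ and a distribution $f$ on $\R$,
\begin{equation}\label{box_r}
\Box\big(b\,f(r)\big)=(\Box b)f(r)+2(Lb)f'(r).
\end{equation}

\begin{lemma}\label{lem_prog}
Let $V$ be admissible. Then $U_V^\pm=\delta(r)\pm\mathbf 1_{\{\pm r>0\}}u^\pm$, where $u^\pm$ is smooth in $(t,x,s)$ on $\{\pm r\geq0\}$, solves $(\Box+V)u^\pm=0$ there, and satisfies
\begin{equation}\label{transport}
2Lu^\pm=-V\quad\text{on }\{r=0\}.
\end{equation}
Moreover, $u^\pm$ is invariant under $(t,s)\mapsto(t+2\pi,s+2\pi)$, vanishes for $|x|>2\rho\pm(t-s)$, and is bounded by $Ce^{C|t-s|}$.
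\end{lemma}

\begin{proof}
We treat the upper sign. The lower one follows by the reflection $(t,x,s)\mapsto-(t,x,s)$. Define $b_l$ by $2Lb_0=-V$ and $2Lb_{l+1}=-(\Box+V)b_l$, with $b_l=0$ for $x\cdot\omega\leq-\rho$. These functions are periodic in $t$, are supported in $x\in\overline B+[0,\infty)\omega$, and grow polynomially with all their derivatives. By \eqref{box_r},
\[
(\Box+V)\Big(\delta(r)+\sum_{l=0}^Nb_l\frac{r_+^l}{l!}\Big)=\big((\Box+V)b_N\big)\frac{r_+^N}{N!}.
\]
The right side is of class $C^{N-1}$, vanishes for $t<s-\rho$, and is compactly supported in $x$ for each $t$. We remove it by solving a Cauchy problem. By finite speed of propagation and energy estimates, the correction is supported in $r\geq0$, grows at most exponentially, and has any prescribed finite smoothness if $N$ is large. Finally, $U_V^+-\delta(r)$ is the forward solution with source $-V\delta(r)$, and this source is supported in $|x|\leq\rho$, $|t-s|\leq\rho$. This gives the support property. Periodicity follows from uniqueness.
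\end{proof}

\subsection{The free resolvent}
For $\Im\lambda>0$, the operator $R_0(\lambda)=(-\Delta-\lambda^2)^{-1}$ has the kernel
\[
\frac i4\Big(\frac{\lambda}{2\pi|x-y|}\Big)^{\nu}H^{(1)}_\nu(\lambda|x-y|),\qquad\nu=\frac n2-1\in\Z.
\]
We regard it as an operator on $L^2(B')$, where $B'$ is a ball containing $\overline B$. Let $\Pi(\lambda)$ be the trace class operator on $L^2(B')$ with kernel
\[
ic_\lambda\int_{\Sp}e^{i\lambda\theta\cdot(x-y)}\,d\theta=\frac i2\Big(\frac{\lambda}{2\pi|x-y|}\Big)^{\nu}J_\nu(\lambda|x-y|),\qquad c_\lambda=\frac{\lambda^{n-2}}{2(2\pi)^{n-1}}.
\]
It is entire and even in $\lambda$. The series for the Hankel function of integer order shows that
\begin{equation}\label{log}
R_0(\lambda)+\frac{\log\lambda}{i\pi}\,\Pi(\lambda)\quad\text{is entire and even in }\lambda,
\end{equation}
with values in the compact operators. Hence $R_0$ continues to the Riemann surface of the logarithm, and
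\begin{equation}\label{sheets}
R_0(e^{im\pi}\lambda)=R_0(\lambda)-m\Pi(\lambda),\qquad m\in\Z.
\end{equation}

We use the standard bound \cite{Ag}
\begin{equation}\label{agmon}
\|R_0(\lambda)\|\leq C|\lambda|^{-1},\qquad|\lambda|\geq1,\quad0\leq\arg\lambda\leq\pi.
\end{equation}
By \eqref{sheets} with $m=1$, the function $\lambda\Pi(\lambda)$ is bounded on the real axis. It has exponential type, so by the Phragm\'en--Lindel\"of principle it is bounded on horizontal strips. Using \eqref{sheets} again, we see that the bound \eqref{agmon} holds on every set on which $|\lambda|\geq1$ and both $\Im\lambda$ and $\arg\lambda$ are bounded.

\subsection{Continuation of the scattered waves}
Let $\T=\R/2\pi\Z$ and $\mathcal H=L^2(\T\times B')$, and expand $f\in\mathcal H$ as $\sum_je^{-ijt}f_j(x)$. With respect to this decomposition, set
\[
\bR^\pm(k)=\bigoplus_{j\in\Z}R_0\big(\pm(k+j)\big),\qquad\pm\Im k\geq0,\quad k\notin\Z,
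\]
where all arguments lie in $[0,\pi]$. Along a compact path in $\C\setminus\Z$, the arguments of the numbers $\pm(k+j)$ stay bounded uniformly in $j$, so the $j$th block is $O(1/|j|)$. Therefore $\bR^\pm$ continues to a holomorphic family of compact operators on the universal cover of $\C\setminus\Z$. By \eqref{agmon}, its norm tends to zero as $\pm\Im k\to\infty$ in the original half-plane. By the analytic Fredholm theorem,
\begin{equation}\label{v_def}
v^\pm(k)=-\bR^\pm(k)\big(I+V\bR^\pm(k)\big)^{-1}Ve_k,\qquad e_k=e^{ikx\cdot\omega},
\end{equation}
is meromorphic on the universal cover.

\begin{lemma}\label{lem_laplace}
If $\pm\Im k$ is sufficiently large, then
\begin{equation}\label{laplace}
v^\pm(k)(t,x)=\int_\R e^{ik(t-s)}\big(U_V^\pm-\delta(r)\big)(t,x;s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Denote the integral by $v$. By Lemma~\ref{lem_prog} it converges, is periodic in $t$ and decays exponentially in $x$. It satisfies $\Box(e^{-ikt}v)=-e^{-ikt}f$ with $f=V(e_k+v)$, that is, $(-\Delta-(k+j)^2)v_j=-f_j$. As $v_j\in L^2(\R^n)$, we get $v=-\bR^\pm(k)f$. Hence $(I+V\bR^\pm(k))f=Ve_k$.
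\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_key}]
We may assume that $\mathcal O$ is bounded and take $B'\supset\mathcal O$. Write $v_i^\pm$ for \eqref{v_def} with $V=V_i$. For $x\in\mathcal O$, the difference $U^+_{V_1}-U^+_{V_2}$ vanishes unless $-2\rho\leq t-s\leq T$. By \eqref{laplace} there is therefore an \emph{entire} function $h:\C\to L^2(\T\times\mathcal O)$ such that
\begin{equation}\label{entire}
\big(v_1^+(k)-v_2^+(k)\big)\big|_{\T\times\mathcal O}=h(k).
\end{equation}
This holds first for large $\Im k$, and then on the whole universal cover.

Fix $k\in\R\setminus\Z$ such that the four operators $I+V_i\bR^\pm(k)$ are invertible. This excludes only countably many $k$. For $N\geq1$ and $z=(z_j)_{|j|\leq N}\in\C^{2N+1}$, put
\[
\Pi_z=\bigoplus_{|j|\leq N}z_j\Pi(k+j),\qquad\bR_z=\bR^+(k)-\Pi_z,
\]
where $\Pi_z$ is zero on the remaining modes. Suppose first that all $z_j$ are even integers. Take a loop based at $k$ that winds $z_j/2$ times around $-j$ for $|j|\leq N$, and zero times around the other integers. By \eqref{sheets}, continuation along this loop turns $\bR^+(k)$ into $\bR_z$, and it does not change $e_k$ or $h(k)$. Thus \eqref{entire} gives
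\begin{equation}\label{z_identity}
\Big(\bR_z(I+V_2\bR_z)^{-1}V_2e_k-\bR_z(I+V_1\bR_z)^{-1}V_1e_k\Big)\Big|_{\T\times\mathcal O}=h(k)
\end{equation}
whenever both inverses exist. We have
\[
I+V_i\bR_z=\big(I+V_i\bR^+(k)\big)\big(I+N_i(z)\big),\qquad N_i(z)=-\big(I+V_i\bR^+(k)\big)^{-1}V_i\Pi_z,
\]
and $N_i(z)$ is of trace class and linear in $z$. By Proposition~\ref{prop_interp}, the identity \eqref{z_identity} holds for all complex $z$ at which both inverses exist.

Now choose $z_j=\operatorname{sgn}(k+j)$. By \eqref{sheets}, the blocks of $\bR_z$ and $\bR^-(k)$ with $|j|\leq N$ coincide, so $\bR_z\to\bR^-(k)$ in norm as $N\to\infty$. The inverses in \eqref{z_identity} thus exist for large $N$, and in the limit we obtain
\[
v_1^-(k)-v_2^-(k)=h(k)=v_1^+(k)-v_2^+(k)\quad\text{on }\T\times\mathcal O.
\]
The $j$th Fourier coefficient of $v_1^\pm(k)-v_2^\pm(k)$ has the form $R_0(\pm(k+j))f_j^\pm$ with $f_j^\pm$ supported in $\overline B$. These two functions are defined on all of $\R^n$, are real analytic outside $\overline B$, and agree on $\mathcal O$. Hence they agree outside $\overline B$. One is outgoing and the other incoming, so both vanish there by Rellich's lemma.

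We have shown that $v_1^\pm(k)=v_2^\pm(k)$ on $\T\times(B'\setminus\overline B)$ for almost all real $k$. By meromorphy this holds also when $\pm\Im k$ is large. Since $B'$ is arbitrary, the claim follows from \eqref{laplace} and the injectivity of the Laplace transform.
\end{proof}

\section{Proof of Theorem~\ref{thm_main} via a strictly pseudo-convex weight}\label{sec_carl}

Fix $x_0$ with $|x_0|=2\rho$, and define
\[
\Psi=|x-x_0|^2-\frac{r^2}{400}\quad\text{on}\quad\mathcal K_s=\{(t,x):|x|\leq\rho,\ |r|\leq120\rho\}.
\]
On $\mathcal K_s$ we have
\[
|\nabla_x\Psi|^2-(\p_t\Psi)^2\geq4|x-x_0|\Big(|x-x_0|-\frac{|r|}{200}\Big)>0.
\]
The second derivative of $\Psi$ along a null line with direction $(1,\theta)$ is $2-(1-\theta\cdot\omega)^2/200>0$. The level sets of $\Psi$ are therefore non-characteristic and strongly pseudo-convex. Put $\phi=e^{\mu\Psi}$ with $\mu$ large and fixed. H\"ormander's Carleman estimate \cite[Theorem 28.2.3 and Proposition 28.3.3]{Ho} gives, for all large $\sigma$,
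\begin{equation}\label{carleman}
\sigma\int e^{2\sigma\phi}\big(|\nabla_{t,x}v|^2+\sigma^2|v|^2\big)\,dt\,dx\leq C\int e^{2\sigma\phi}|\Box v|^2\,dt\,dx
\end{equation}
for smooth $v$ supported in a fixed neighborhood of $\mathcal K_s$. By mollification, \eqref{carleman} holds for all $v\in H^1$ supported in $\mathcal K_s$ with $\Box v\in L^2$. By translation invariance, the constants do not depend on $s$.

\begin{lemma}\label{lem_flux}
Let $V$ be admissible. Let $v$ be continuous, supported in $\mathcal K_s$, and smooth on each of the sets $\{\pm r\geq0\}$. Then for large $\sigma$, uniformly in $s$,
\[
\int_{r=0}e^{2\sigma\phi}|Lv|^2\,dx\leq C\int e^{2\sigma\phi}|(\Box+V)v|^2\,dt\,dx.
\]
\end{lemma}

\begin{proof}
The field $L$ is tangent to $\{r=0\}$ and $v$ has no jump there. By \eqref{box_r}, $\Box v$ has no singular part, so \eqref{carleman} applies. Multiply the identity
\[
2\Re(\overline{\p_tv}\,\Box v)=\p_t|\nabla_{t,x}v|^2-2\operatorname{div}_x\Re(\overline{\p_tv}\,\nabla_xv)
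\]
by $e^{2\sigma\phi}$ and integrate over $\{r>0\}$. The flux density on $\{r=0\}$ is $|\nabla_{t,x}v|^2+2\Re(\overline{\p_tv}\,\omega\cdot\nabla_xv)\geq|Lv|^2$. Hence
\[
\int_{r=0}e^{2\sigma\phi}|Lv|^2\,dx\leq C\int e^{2\sigma\phi}\big(\sigma|\nabla_{t,x}v|^2+|\Box v|^2\big)\leq C\int e^{2\sigma\phi}|\Box v|^2.
\]
For large $\sigma$, \eqref{carleman} allows us to replace $\Box$ by $\Box+V$ on the right.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $q=V_1-V_2$ and let $u_i^\pm$ be given by Lemma~\ref{lem_prog} for $V_i$. Define $w=u_1^\pm-u_2^\pm$ on $\{\pm r>0\}$. By Theorem~\ref{thm_key}, $w=0$ for $|x|>\rho$. By \eqref{transport}, both one-sided traces of $w$ on $\{r=0\}$ solve $2Lw=-q$. Both vanish for $|x|>\rho$, so they are equal and $w$ is continuous. On $\{\pm r>0\}$ we have $(\Box+V_1)w=-qu_2^\pm$.

Choose $\chi\in C_c^\infty(-120\rho,120\rho)$ equal to one on $[-60\rho,60\rho]$, and apply Lemma~\ref{lem_flux} to $v=\chi(r)w$. The terms containing derivatives of $\chi$ are bounded uniformly in $s$, and are supported where $\Psi\leq0$, that is, $\phi\leq1$. Regarding $\phi$ as a function of $(r,x)$, we obtain
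\begin{multline*}
\int_Be^{2\sigma\phi(0,x)}|q(s+x\cdot\omega,x)|^2\,dx\\
\leq C\int_B\int_{|r|\leq120\rho}e^{2\sigma\phi(r,x)}|q(s+r+x\cdot\omega,x)|^2\,dr\,dx+Ce^{2\sigma}.
\end{multline*}
Integrate over $s\in[0,2\pi]$ and put $m(x)=\int_0^{2\pi}|q(t,x)|^2dt$. Since $\phi(r,x)\leq\phi(0,x)-cr^2$ on $\mathcal K_s$ for some $c>0$, we get
\[
\int_Be^{2\sigma\phi(0,x)}m(x)\,dx\leq C\sigma^{-1/2}\int_Be^{2\sigma\phi(0,x)}m(x)\,dx+Ce^{2\sigma}.
\]
The first term on the right is absorbed for large $\sigma$. As $\phi(0,x)\geq e^{\mu\rho^2}>1$ on $B$, letting $\sigma\to\infty$ gives $m=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_fixed}]
Choose $B$ containing both supports. The amplitudes are real analytic in $\theta$, so they agree for all $\theta$. For time-independent $V$ and non-integer $k>0$, the function \eqref{v_def} with the upper sign is $\psi-e_k$. By Rellich's lemma, $v_1^+(k)=v_2^+(k)$ outside $\overline B$ for $k\in I\setminus\Z$, and hence for large $\Im k$. Lemma~\ref{lem_laplace} gives \eqref{data}, and Theorem~\ref{thm_main} applies.
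\end{proof}

\section{Proof of Theorem~\ref{thm_metric} via the spectrum of the scattering matrix}

\subsection{Spectral projections}
Let $H$ be as in \eqref{H}. Its resolvent $R_H(k):L^2_{\rm comp}\to H^2_{\rm loc}$ continues meromorphically to the Riemann surface of the logarithm \cite{SZ}. By Rellich's lemma and unique continuation it has no poles with $\arg k\in\{0,\pi\}$. The operator $\cT(k)=Q-QR_H(k)Q$ maps smooth functions to smooth functions supported in $\overline B$, and
\[
a(k,\theta,\omega)=\int e^{-ikx\cdot\theta}\,\cT(k)e^{ikx\cdot\omega}\,dx.
\]
The resolvent identities $\cT=Q-\cT R_0Q=Q-QR_0\cT$ imply that, away from poles,
\begin{equation}\label{T_identity}
\cT(k')-\cT(k)=\cT(k)\big(R_0(k)-R_0(k')\big)\cT(k').
\end{equation}

For $k>0$ let $Ef(\theta)=\int e^{-ikx\cdot\theta}f(x)\,dx$, so that $\Pi(k)=ic_kE^*E$. On $L^2(\Sp)$ define
\[
A=A(k)=c_kE\cT(k)E^*,\qquad S=I-iA.
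\]
We identify operators on the sphere with their kernels, so $A(\theta,\omega)=c_ka(k,\theta,\omega)$. The operator $\cT(e^{i\pi}k)$ is both the formal adjoint and the complex conjugate of $\cT(k)$. Hence \eqref{sheets} and \eqref{T_identity} give $A^*-A=iAA^*$. So $S$ is unitary, and $A$ is normal and of trace class. We also have $\mathcal CA\mathcal C=A^*$, where $\mathcal C\varphi(\theta)=\overline{\varphi(-\theta)}$. Every eigenspace of $A$ therefore has an orthonormal basis fixed by $\mathcal C$. Eigenfunctions with nonzero eigenvalue are real analytic.

For $\alpha\neq0$ let $P_\alpha$ be the orthogonal projection onto $\ker(A-\alpha)$. It is zero if $\alpha$ is not an eigenvalue.

\begin{proposition}\label{prop_proj}
Let $H_1,H_2$ be as in \eqref{H} and fix $\theta,\omega\in\Sp$. If $a_1(k,\theta,\omega)=a_2(k,\theta,\omega)$ for all $k\in I$, then $P_{1,\alpha}(\theta,\omega)=P_{2,\alpha}(\theta,\omega)$ for all $k>0$ and all $\alpha\neq0$.
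\end{proposition}

\begin{proof}
Put $A^{[z]}=(I-izA)^{-1}A$. For an integer $m$, the operator $I-imA=(1-m)I+mS$ is invertible, because $S$ is unitary and $|1-m|\neq|m|$. If $m$ is even and $e^{im\pi}k$ is not a pole, then \eqref{sheets} and \eqref{T_identity} give
\[
A^{[m]}(\theta,\omega)=c_k\,a(e^{im\pi}k,\theta,\omega).
\]
By analytic continuation, $A_1^{[m]}(\theta,\omega)=A_2^{[m]}(\theta,\omega)$ for $k$ outside a discrete set, and by continuity for all $k>0$. Now
\[
A^{[z]}(\theta,\omega)=A(\theta,\omega)+iz\int_{\Sp}A(\theta,\theta')\big[(I-izA)^{-1}A(\cdot,\omega)\big](\theta')\,d\theta'.
\]
By Proposition~\ref{prop_interp}, the meromorphic functions $z\mapsto A_i^{[z]}(\theta,\omega)$ coincide. In terms of eigenvalues,
\[
A^{[z]}(\theta,\omega)=A(\theta,\omega)+\sum_{\alpha\neq0}\frac{iz\alpha^2}{1-iz\alpha}P_\alpha(\theta,\omega),
\]
where $\sum|\alpha|^2|P_\alpha(\theta,\omega)|<\infty$ by Bessel's inequality. It remains to compare the residues at $z=1/(i\alpha)$.
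\end{proof}

We will use the following elementary fact twice.

\begin{lemma}\label{lem_split}
Let $A(\tau)$ be a smooth family of compact normal operators. Let $\varphi,\varphi'$ be orthogonal eigenvectors of $A(0)$ with the same eigenvalue $\alpha\neq0$. If $\langle\dot A(0)\varphi,\varphi'\rangle\neq0$, then $\alpha$ splits into at least two distinct eigenvalues for some arbitrarily small $\tau$.
\end{lemma}

\begin{proof}
Otherwise the Riesz projection $P(\tau)$ near $\alpha$ satisfies $A(\tau)P(\tau)=\alpha(\tau)P(\tau)$ for small $\tau$, with $\alpha(\tau)$ smooth. Differentiation shows that $P(0)\dot A(0)P(0)$ is a multiple of $P(0)$, contrary to the hypothesis.
\end{proof}

\subsection{Generic metrics}

\begin{lemma}\label{lem_generic}
Fix $k>0$ and $\omega\in\Sp$. For all metrics in a dense $G_\delta$ subset of $\mathcal G$, the operator $A(k)$ is injective, its eigenvalues are simple, and none of its eigenfunctions vanishes at $\omega$.
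\end{lemma}

\begin{proof}
By the Neumann series, the kernel of $A$ depends smoothly on the metric. For $\epsilon>0$ and $f\in L^2(\Sp)$, the following conditions are therefore open:
\begin{enumerate}
\item[(a)] the eigenvalues with $|\alpha|\geq\epsilon$ are simple, and their eigenfunctions do not vanish at $\omega$;
\item[(b)] $\operatorname{dist}(f,\operatorname{Ran}A)<\epsilon$.
\end{enumerate}
A normal operator is injective exactly when its range is dense. By Baire's theorem it suffices to show that each of (a) and (b) holds on a dense set.

For (a), let $u^+_\varphi$ and $u^-_\varphi$ be the solutions of $Hu=k^2u$ that differ from $E^*\varphi$ by an outgoing and an incoming wave, respectively. Then $\overline{u^+_\varphi}=u^-_{\mathcal C\varphi}$. By \eqref{sheets},
\[
u^+_\varphi=E^*\varphi-R_0(k)Qu^+_\varphi=E^*S\varphi-R_0(e^{i\pi}k)Qu^+_\varphi,
\]
so $u^+_\varphi=u^-_{S\varphi}$. Thus, if $\varphi=\mathcal C\varphi$ is an eigenfunction, then $|g_0|^{-1/4}u^+_\varphi$ is a constant multiple of a nonzero real solution $v$ of $(\Delta_{g_0}+k^2)v=0$. By unique continuation, $dv\neq0$ on an open dense set.

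Suppose that $\varphi,\varphi'$ are orthogonal, fixed by $\mathcal C$, and belong to the same nonzero eigenvalue. Let $v,v'$ be the corresponding real solutions. Vary the metric without changing its volume form. The derivative of $g_0^{-1}$ can then be any trace-free symmetric tensor $h$ with compact support in $B$. Since $\dot\cT=(I-QR_H)\dot Q(I-R_HQ)$, we have
\[
\langle\dot A\varphi,\varphi'\rangle=c_k\int(\dot Qu^+_\varphi)\,u^+_{\varphi'}\,dx=c\int h(dv,dv')\,dV_{g_0},\qquad c\neq0.
\]
The symmetric product of two nonzero real covectors is never a multiple of $g_0$. Hence some $h$ makes the integral nonzero, and the eigenvalue splits by Lemma~\ref{lem_split}. Choose $\epsilon'\in(0,\epsilon)$ different from the modulus of every eigenvalue. Under small perturbations the total multiplicity in $|\alpha|>\epsilon'$ is constant, so finitely many splittings make all these eigenvalues simple. Their eigenfunctions are real analytic, so a small rotation of the metric moves their zero sets off $\omega$. Thus (a) is dense.

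For (b), we show that $A$ is injective for a dense set of metrics. We may start from a metric that is Euclidean outside a smaller concentric ball $B_0$. Take a ball $B_1$ with closure in $B\setminus\overline{B_0}$, and a function $\chi\in C_c^\infty(B_1)$ that is radial about the center of $B_1$ and equal to one near it. Multiply the metric by $e^{2\tau\chi}$. Suppose that $A\varphi=0$ with $\varphi\neq0$. By Rellich's lemma, $u_\varphi^+=E^*\varphi$ outside $B_0\cup B_1$. Some spherical harmonic component of $E^*\varphi$ about the center of $B_1$ is nonzero, say of degree $l$. Hence the regular solutions of the $l$th radial equation, for the parameters $\tau$ and $0$, have proportional Cauchy data on $\p B_1$.

Their Wronskian $W_l(\tau)$ on $\p B_1$ is real analytic in $\tau$. If it vanished identically, then the Pr\"ufer angle of the regular solution at $\p B_1$ would be constant in $\tau$, and so would its number of zeros. But near the center this solution is a multiple of $\varrho^{-\nu}J_{l+\nu}(ke^\tau\varrho)$, with $\varrho$ the radius, and the number of its zeros tends to infinity with $\tau$. Thus each $W_l$ has countably many zeros, and $A$ is injective for all but countably many $\tau$.
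\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_metric}]
Let $\mathcal G_\omega$ be the intersection of the sets in Lemma~\ref{lem_generic} over rational $k>0$. The data agree for all $\theta$ by analyticity. Fix a rational $k>0$ and let $\varphi$ be a normalized eigenfunction of $A_1$, with eigenvalue $\alpha$. By Proposition~\ref{prop_proj},
\[
P_{2,\alpha}(\cdot,\omega)=P_{1,\alpha}(\cdot,\omega)=\overline{\varphi(\omega)}\,\varphi\neq0,
\]
so $A_2\varphi=\alpha\varphi$. These eigenfunctions form a basis, and hence $A_1(k)=A_2(k)$. By continuity this holds for all $k>0$.

The rest is classical. By Rellich's lemma, the solutions $u^+_\varphi$ for the two metrics agree outside $B$. Let $k^2$ be a Dirichlet eigenvalue of neither metric on $B$. Then the traces of these solutions are dense in $H^{1/2}(\p B)$. Indeed, if $f$ annihilates them, then $R_{H_1}(k)(f\delta_{\p B})$ has zero far field, so it vanishes outside $B$ and then inside $B$, and $f=0$. The Dirichlet-to-Neumann maps of $\Delta_{g_1}+k^2$ and $\Delta_{g_2}+k^2$ on $B$ therefore agree for all but countably many $k>0$. These maps determine the boundary spectral data \cite{KKLM}, which determine the metric up to a diffeomorphism fixing the boundary \cite{BeK}.
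\end{proof}

\section{Proof of Theorem~\ref{thm_back} via low frequency asymptotics}

In this section $H=-\Delta+V$. When two potentials are compared, we enlarge $B$ so that it contains both supports. Backscattering data are real analytic in $\omega$, so we may assume that $\Theta=\Sp$. If $\{\varphi_j\}$ is an orthonormal basis of $\ker(A-\alpha)$ fixed by $\mathcal C$, then
\begin{equation}\label{squares}
P_\alpha(\omega,-\omega)=\sum_j\varphi_j(\omega)^2.
\end{equation}
By Proposition~\ref{prop_proj}, the data determine these sums of squares. The functions $\varphi_j$ are complex, so we must rule out cancellations in multiple eigenspaces.

\subsection{Removing the logarithm}
For $b\in\R$ and $k>0$, define on $L^2(B)$
\[
G_b(k)=R_0(k)+\ell\,c_kE^*E,\qquad\ell=\frac{\log k+b}{\pi}-\frac i2.
\]
This operator is real and symmetric, and by \eqref{log} it extends to an even entire function of $k$. For $n\geq4$ the kernel of $G_b(0)$ is the Newtonian kernel. For $n=2$ it is $-(2\pi)^{-1}(\log|x-y|+\gamma-b)$, with an absolute constant $\gamma$.

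The operator $I+VG_b(k)$ is invertible if and only if $I+\ell A$ is. For all but countably many $b$ this is the case at $k=1$. Whenever it is the case at some $k\in\C$, the function $\cT_b=(I+VG_b)^{-1}V$ is even and meromorphic on $\C$, with principal parts of finite rank. We then put
\begin{equation}\label{K_def}
K_b(k)=c_kE\cT_b(k)E^*=(I+\ell A)^{-1}A.
\end{equation}
This operator is self-adjoint for $k>0$ away from its poles,and it extends meromorphically to $\C$. It has the same eigenspaces as $A$, and the map relating the eigenvalues does not depend on $V$. Thus the data determine the sums \eqref{squares} for the nonzero eigenvalues of $K_b$.

Let $\mathcal Y_l$ be the space of spherical harmonics of degree $l$. We factor $E^*=F(k)D(k)$, where for $Y\in\mathcal Y_l$
\[
D(k)Y=(ik)^lY,\qquad F(k)Y(x)=(2\pi)^{n/2}\,\frac{J_{l+\nu}(k|x|)}{k^l(k|x|)^{\nu}}\,Y\Big(\frac x{|x|}\Big).
\]
The bound $|J_\mu(z)|\leq|z/2|^\mu/\Gamma(\mu+1)$ for real $z$ shows that $F(k):L^2(\Sp)\to L^2(B)$ is norm continuous at $k=0$. The function $F(0)Y$ is a positive multiple, depending only on $l$ and $n$, of the harmonic polynomial extending $Y$. We have
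\begin{equation}\label{graded}
K_b=c_kD^*M_bD,\qquad M_b=F^*\cT_bF.
\end{equation}
Let $d_1\leq d_2\leq\cdots$ list the numbers $n-2+2l$, each repeated $\dim\mathcal Y_l$ times.

\begin{lemma}\label{lem_count}
Let $V$ be real and let $\cT_b$ be meromorphic. Suppose that there are functions $\kappa_j(k)$, $j\geq1$, with the following property. For each $N$ and all small $k>0$, the numbers $\kappa_1,\dots,\kappa_N$ are distinct eigenvalues of $K_b(k)$, and $|\kappa_j|\geq\epsilon_jk^{d_j}$ with constants $\epsilon_j>0$. Then each $\kappa_j$ is simple for small $k$. Moreover, there is $p$ such that for every $N$,
\begin{equation}\label{remainder}
\Big\|K_b(k)-\sum_{j\leq N}\kappa_j\langle\,\cdot\,,\varphi_j\rangle\varphi_j\Big\|=O(k^{d_{N+1}-p}),
\end{equation}
where $\varphi_j$ is a normalized eigenfunction for $\kappa_j$.
\end{lemma}

\begin{proof}
The principal part of $\cT_b$ at zero has finite rank. Hence there is $p$, independent of $N$, such that $\prod_{j\leq N}s_j(M_b)\leq C_Nk^{-p}$. Horn's inequality $\prod_{j\leq N}s_j(XY)\leq\prod_{j\leq N}s_j(X)s_j(Y)$, see \cite[Chapter II]{GK}, and \eqref{graded} give
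\[
\prod_{j\leq N+1}s_j(K_b)\leq C_Nk^{d_1+\dots+d_{N+1}-p}.
\]
The left side is at least $|\kappa_1\cdots\kappa_N|$ times the norm in \eqref{remainder}. This proves \eqref{remainder}. If $\kappa_j$ is multiple and $N\geq j$, then that norm is at least $\epsilon_jk^{d_j}$. For $d_{N+1}-p>d_j$ this is impossible when $k$ is small.
\end{proof}

\subsection{Generic potentials}
Write $\mathcal Y_{<l}=\bigoplus_{l'<l}\mathcal Y_{l'}$. Let $M_{<<}$, $M_{<l}$, $M_{l<}$, $M_{ll}$ be the blocks of $M_0(k)$ on $\mathcal Y_{<l}\oplus\mathcal Y_l$.

\begin{definition}\label{def_V}
The set $\mathcal V$ consists of those real smooth $V$ supported in $\overline B$ that satisfy the following at $k=0$, for every $l\geq0$. The operators $I+VG_0$ and $M_{<<}$ are invertible, and the eigenvalues of
\[
\Sigma_l=M_{ll}-M_{l<}M_{<<}^{-1}M_{<l}
\]
are simple and nonzero.
\end{definition}

These conditions do not change when $B$ is enlarged.

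\begin{lemma}
The set $\mathcal V$ is a dense $G_\delta$ set.
\end{lemma}

\begin{proof}
For fixed $l$ the condition is open. On a line through a potential that satisfies it, the condition fails only at the zeros and poles of finitely many nonzero meromorphic functions. It therefore suffices to find, for each $l$, one potential that satisfies it.

Let $V=\epsilon W$ with $W>0$ in $B$. As $\epsilon\to0$, the operator $M_0(0)/\epsilon$ tends to the positive definite operator $F(0)^*WF(0)$. The limit of $\Sigma_l/\epsilon$ is the form $\int Wh_Yh_{Y'}\,dx$ on real $Y,Y'\in\mathcal Y_l$. Here $h_Y$ is the component of $F(0)Y$ that is orthogonal in $L^2(W\,dx)$ to the harmonic polynomials of lower degree. By this orthogonality, the first variation of the form in $W$ is $\int\dot Wh_Yh_{Y'}\,dx$. For $Y,Y'\neq0$ it is nonzero for some $\dot W\in C_c^\infty(B)$. By Lemma~\ref{lem_split}, finitely many small changes of $W$ make all eigenvalues simple. We then take $\epsilon$ small.
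\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_back} for $V_1\in\mathcal V$]
We first verify the hypothesis of Lemma~\ref{lem_count} for $V_1$ and $b=0$. Let $Y$ be a unit eigenvector of $\Sigma_l$ with eigenvalue $\sigma$, and put
\[
Y'=-M_{<<}(k)^{-1}M_{<l}(k)Y,\qquad y=(ik)^lD^{-1}(Y+Y')=Y+O(k).
\]
The vector $M_0(k)(Y+Y')$ is bounded, has no component in $\mathcal Y_{<l}$, and has the component $\sigma Y+o(1)$ in $\mathcal Y_l$. By \eqref{graded}, $K_0y=c_kk^{2l}(\sigma y+o(1))$. Since $K_0$ is self-adjoint, it has an eigenvalue $c_kk^{2l}(\sigma+o(1))$. As $l$ and $\sigma$ vary, we obtain the required functions $\kappa_j$.

Choose $b$ so that $\cT_b$ is meromorphic for both potentials, and so small that $|b|\,\|K_{1,0}(k)\|\leq\pi/2$ near $k=0$. The first index now refers to the potential. Since $K_{1,b}=(I+bK_{1,0}/\pi)^{-1}K_{1,0}$, the hypothesis of Lemma~\ref{lem_count} holds for $K_{1,b}$ as well. From now on $\kappa_j$ denotes the corresponding eigenvalue of $K_{1,b}$.

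By the lemma, $\kappa_j$ is simple for small $k$. Its sum \eqref{squares} is thus a single square $\varphi_j^2$, which does not vanish identically. Hence $\kappa_j$ is an eigenvalue of $K_{2,b}$. Now Lemma~\ref{lem_count} applies to $V_2$, and shows that $\kappa_j$ is simple for $K_{2,b}$ too. The two eigenfunctions have the same square and are real analytic, so they agree up to sign.

By \eqref{remainder}, $K_{1,b}-K_{2,b}$ vanishes to infinite order as $k\to0^+$. Being meromorphic, it vanishes identically. Thus $A_1=A_2$ by \eqref{K_def}, and $V_1=V_2$ by Corollary~\ref{cor_fixed}.
\end{proof}

\subsection{The zero potential}

\begin{proof}[Proof of Theorem~\ref{thm_back} for $V_1=0$]
We write $V=V_2$, so that $a(k,-\omega,\omega)=0$ for all $k$ and $\omega$.

\emph{Step 1: $H\geq0$.} Continuation to $k=i\kappa$, $\kappa>0$, gives
\begin{equation}\label{imag}
\big\langle(H+\kappa^2)^{-1}Ve,Ve\big\rangle=\int Ve^2\,dx,\qquad e=e^{-\kappa x\cdot\omega}.
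\end{equation}
Suppose that $H$ has a lowest eigenvalue $-\kappa_0^2<0$, with eigenfunction $u>0$. The right side of \eqref{imag} has no pole, so $\int Vu\,e^{-\kappa_0x\cdot\omega}dx=0$ for all $\omega$. Outside $B$, the spherical means of $u=-R_0(i\kappa_0)Vu$ are multiples of the average of this integral over $\omega$. Hence they vanish, which contradicts $u>0$.

\emph{Step 2: $\cT_b$ is holomorphic at $k=0$ for some $b$.} Let $\mathcal E(f)=\int(|\nabla f|^2+Vf^2)\,dx\geq0$. The Cauchy--Schwarz inequality and \eqref{imag}, with $\kappa\to0$, give
\begin{equation}\label{form}
\Big(\int Vf\,dx\Big)^2\leq\mathcal E(f)\int V\,dx
\end{equation}
for real, compactly supported Lipschitz functions $f$.

Let $u$ be a real solution of $Hu=0$ that tends to zero at infinity. Then $u=O(|x|^{2-n})$ if $n\geq4$, and $u=O(|x|^{-1})$ if $n=2$. For standard cutoffs $\chi_R=\chi(\cdot/R)$ we get
\[
\mathcal E(\chi_R|u|)=\int|\nabla\chi_R|^2u^2\,dx\to0.
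\]
Since $\mathcal E\geq0$, it follows that $H|u|=0$, and \eqref{form} gives $\int\Delta|u|\,dx=\int V|u|\,dx=0$. The spherical means of $|u|$ outside $B$ are therefore constant, and hence zero. By Harnack's inequality, $u=0$.

If $(I+VG_b(0))f=0$, then $u=-G_b(0)f$ solves $Hu=0$ and $f=Vu$. For $n\geq4$ this $u$ decays, so $f=0$. For $n=2$, a nonzero $f$ gives $u=c(\log|x|+\gamma-b)+O(|x|^{-1})$ with $c\neq0$. By Green's identity, this can happen for at most one value of $b$. We fix $b$ such that $I+VG_b(0)$ is invertible, and expand
\[
G_b=G^{(0)}+k^2G^{(2)}+\cdots,\qquad\cT_b=\cT^{(0)}-k^2\cT^{(0)}G^{(2)}\cT^{(0)}+\cdots.
\]

\emph{Step 3: $K_b/c_k=O(k^3)$.} Let $h=1-G^{(0)}\cT^{(0)}1$, so that $Hh=0$ and $\cT^{(0)}1=Vh$. The first Taylor coefficients of the kernel of $K_b/c_k$ are
\begin{gather*}
Z_0=\int Vh\,dx,\qquad Z_1=i(\omega-\theta)\cdot\int xVh\,dx,\\
Z_2=\int(\theta\cdot x)\,\cT^{(0)}(\omega\cdot x)\,dx-\frac{p(\theta)+p(\omega)}2,
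\end{gather*}
where
\[
p(\omega)=\langle G^{(2)}Vh,Vh\rangle+\int(\omega\cdot x)^2Vh\,dx.
\]
All the sums \eqref{squares} vanish, so $K_b^m(\omega,-\omega)=0$ for every $m\geq2$. The same is then true of the powers of the first nonzero coefficient $Z_d$. As $Z_d$ is self-adjoint and of finite rank, each of its spectral projections with nonzero eigenvalue vanishes at the points $(\omega,-\omega)$, and so does $Z_d$ itself. This excludes $d=0$ and $d=1$.

Suppose that $d=2$. The first term of $Z_2$ acts on odd functions and the second on even functions. The second has at most one positive and one negative eigenvalue, counted with multiplicity. For a nonzero eigenvalue of $Z_2$, choose a real orthonormal basis of the eigenspace, consisting of even functions $f_i$ and odd functions $f'_j$. There is at most one $f_i$. The vanishing of the projection means that $\sum f_i^2=\sum(f_j')^2$. Integrating over the sphere, we see that there is exactly one function of each kind. By analyticity they agree up to sign, which their parities forbid. Hence $Z_0=Z_1=Z_2=0$.

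\emph{Step 4: $V=0$.} Let $v=x_1-G^{(0)}\cT^{(0)}x_1$, so that $Hv=0$. By Step 3, $Vh$ is orthogonal to the harmonic polynomials of degree at most two, and $Vv=\cT^{(0)}x_1$ is orthogonal to those of degree at most one. Therefore
\[
h=1+O(|x|^{-n-1}),\qquad v=x_1+O(|x|^{-n}),\qquad G^{(2)}Vh=O(\log|x|),
\]
with corresponding bounds for the derivatives. We have $Vh=\Delta(h-1)$ and $\Delta G^{(2)}Vh=-G^{(0)}Vh=h-1$. Integration by parts gives
\begin{equation}\label{mass}
0=p(\omega)=\int(h-1)^2\,dx+2\int(h-1)\,dx=\int(h^2-1)\,dx.
\end{equation}

The negative part of $h$ has compact support and satisfies $\mathcal E=0$. It is thus a solution, and it vanishes by Harnack's inequality. Hence $h>0$. The function $y=v/h=x_1+O(|x|^{-n})$ solves $\operatorname{div}(h^2\nabla y)=0$. On the ball $B_R$ of radius $R\to\infty$, the divergence theorem gives
\[
\int_{B_R}h^2\nabla y\cdot\nabla(y-x_1)\,dx=o(1),\qquad\int_{B_R}h^2\p_1y\,dx=|B_R|+o(1).
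\]
Together with \eqref{mass}, this yields
\[
\int_{B_R}h^2|\nabla(y-x_1)|^2\,dx=\int_{B_R}h^2\,dx-|B_R|+o(1)=o(1).
\]
Thus $y=x_1$, and the equation for $y$ becomes $\p_1h^2=0$. Since $h\to1$ at infinity, $h=1$ and $V=\Delta h/h=0$.
\end{proof}

\end{document}
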